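\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbf{R}}
\newcommand{\BH}{\mathbf{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\epsilon}
\newcommand{\wM}{\widehat{M}}
\newcommand{\wF}{\widehat{\mathcal{F}}}
\newcommand{\So}{S^{\circ}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}

\begin{document}

\title[The Embedded Plateau Problem up to the Boundary]{Existence and Regularity up to the Boundary for the Embedded Plateau Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a smooth curve in a closed $3$-manifold, with no convexity assumption. We minimize area among embedded disks, among embedded orientable surfaces of bounded genus, or in an incompressible isotopy class, with boundary $\Gamma$. In each case there is a minimizer which is a uniform limit of embeddings and has no branch points. It is smooth up to its boundary, and it is $C^{1,1/2}$ on both sides of the compact set where its interior touches $\Gamma$. Its second fundamental form is bounded by a multiple of $\operatorname{dist}(\cdot,\Gamma)^{-1/2}$.
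\end{abstract}

\maketitle

\section{Introduction}

The classical existence theorems for embedded least area surfaces of controlled topology require the boundary curve to lie on a convex or mean convex barrier. This is so for disks \cite{AS}, \cite{MY}, for surfaces of bounded genus \cite{AS}, \cite{Jo}, \cite{Wh}, and for incompressible surfaces \cite{HS}. Hardt and Simon \cite{HaS} proved boundary regularity for area minimizing currents without a barrier, but there the topology cannot be prescribed.

\medskip
\noindent{\bf Embedded Plateau Problem:} Given an arbitrary smooth curve $\Gamma$, minimize area among the embedded surfaces of a given topological kind which span $\Gamma$, and describe the minimizer.
\medskip

Without a barrier, the interior of the surface may press against $\Gamma$, so that $\Gamma$ is both a boundary and an obstacle. Coskunuzer \cite{Co} posed this problem for disks. His main theorem gives a continuous minimizing disk which is smooth, minimal and embedded away from $\Gamma$. It asserts no regularity at any point of $\Gamma$. It leaves open whether sheets accumulate or spiral there, whether the disk branches, and whether interior points of contact can approach the boundary of the disk.

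The local theory of thin obstacles does not answer these questions. The $C^{1,1/2}$ regularity suggested in \cite[Remark 3.2]{Co} for $\BR^3$ presupposes that the disk splits into graphs near $\Gamma$. Calegari and Gabai \cite{CG} treat closed surfaces wrapped around geodesics in hyperbolic manifolds. For a perimeter minimizing set in $\BR^n$ containing a prescribed thin obstacle, Fern\'andez-Real and Serra \cite{FRS} prove $C^{1,\beta}$ regularity for every $\beta<1/2$. Focardi and Spadaro \cite{FS} reach $\beta=1/2$ for Euclidean graphs over a flat obstacle. In those three papers, no sheet of the unknown surface ends on the obstacle.

We determine the structure of the minimizer at every point, and we do so in every genus.

\medskip
\noindent{\bf Theorem 3.1} (short form){\bf :} Let $\F$ be a nonempty class of embedded surfaces with smooth boundary $\Gamma$ in a closed $3$-manifold, of one of the three kinds in Definition 2.1: disks, surfaces of genus at most $n$, or an incompressible isotopy class. Then the infimum of area over $\F$ is attained by a map $\varphi:S\to M$ which is a uniform limit of embeddings with images in $\F$. The coincidence set $\lambda=\varphi^{-1}(\Gamma)-\partial S$ is compact, and $\varphi$ is a smooth minimal immersion on $S-\lambda$, including $\partial S$. Near each point of $\lambda$, the surface is either a pair of smooth minimal half-disks with a common edge, or a graph which solves the thin obstacle problem and is $C^{1,1/2}$ on each side.
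\medskip

For disks, we also prove that $\varphi$ is injective away from $\Gamma$, and that every minimizing sequence subconverges as varifolds to such a disk. The exponent $1/2$ is the best possible for the thin obstacle problem (Section 4). Note that $\varphi$ has no boundary branch points. The corresponding question for Douglas--Rad\'o disks is a delicate one; see \cite{Ga}, \cite{Gu} for recent work.

The proof begins as in \cite{CG} and \cite{Co}: we drill out $\Gamma$, make the new boundary mean convex, and minimize. We choose the metrics so that the minimizers have bounded total curvature. A growth estimate for the Gauss map then splits the limit near $\Gamma$ into finitely many half-sheets. The main work is to show that the pattern in which these are glued cannot change along $\Gamma$. This combines an angle condition, the Hopf lemma, and incompressibility in a thin tube.

Several of the analytic devices are borrowed. The Gauss map estimate adapts the classical H\"older estimate for quasiconformal maps \cite{Ni}, with Widman's hole filling. The use of the Hopf lemma on tangent sheets comes from \cite{HaS}. The role of the tangential derivative goes back to Lewy \cite{Le}, and obtaining the exponent $1/2$ from an eigenvalue is in the spirit of \cite{AC}. The two local models are those of \cite{FRS}. We do not use the theorem of \cite{Co}.

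Section 2 contains the definitions and the quoted results. Section 3 contains the proof, and Section 4 discusses sharpness.

\section{Preliminaries}

Throughout, $(M,g)$ is a compact smooth Riemannian $3$-manifold whose boundary is empty or strictly mean convex, and $\Gamma$ is a smooth link in its interior. A {\em spanning surface} is a smooth, compact, connected, embedded, two-sided surface in the interior of $M$ with boundary $\Gamma$. We write $|\cdot|$ for area, $\nu$ for the unit normal, and $A$ for the second fundamental form.

\begin{defn}
An {\em admissible class} is a nonempty class $\F$ of one of the following kinds.
\begin{itemize}
\item[(A)] All embedded disks spanning a knot $\Gamma$.
\item[(B)] All spanning surfaces of genus at most $n$, where $\Gamma$ is a knot and $M$ is orientable.
\item[(C)] The isotopy class rel $\Gamma$ of a spanning surface whose interior is $\pi_1$-injective in $M-\Gamma$, where $M$ is orientable and $M-\Gamma$ is irreducible.
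\end{itemize}
\end{defn}

Let $r$ be the distance to $\Gamma$. In a thin tube $\{r\le 2r_0\}$ we use Fermi coordinates $(t,x,y)$, where $t$ is arclength on $\Gamma$ and $x+iy=re^{i\theta}$ refers to a parallel normal frame. The forms $dt$ and $d\theta$ are defined on the whole tube, and
$$g=dt^2+dr^2+r^2d\theta^2+q,$$
where $q$ is smooth, $q=O(r)$ and $q(\partial_r,\cdot)=0$. Let $\nu_r,\nu_\theta$ be the components of $\nu$ along the unit vectors in the directions $\partial_r,\partial_\theta$. On a minimal surface in the tube,
\begin{equation}\label{lap}
|\nabla r|^2=1-\nu_r^2,\qquad \Delta r=\frac{1-\nu_\theta^2}{r}+O(1).
\end{equation}
We take $r_0$ so small that $\Delta r>0$ at critical points of $r$. Thus $r$ has no interior local maximum on such a surface.

\begin{defn}
Let $S$ be a compact surface, and let $\varphi:S\to M$ be a continuous map taking $\partial S$ homeomorphically onto $\Gamma$. Put $\lambda=\varphi^{-1}(\Gamma)-\partial S$. We call $\varphi$ a {\em wrapped minimal surface} if the following hold.
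\begin{enumerate}
\item The set $\lambda$ is compact. For a suitable smooth structure on $S-\lambda$, the map $\varphi$ is a smooth minimal immersion there, up to and including $\partial S$.
\item The set $\Sigma=\varphi(S)-\Gamma$ is a properly embedded minimal surface in $M-\Gamma$, finitely covered by $\varphi^{-1}(\Sigma)$.
\item Each point of $\lambda$ has a neighborhood on which $\varphi$ parametrizes one of the following.
\begin{enumerate}
\item Two minimal half-disks, possibly equal, which are smooth up to a common edge in $\Gamma$ and are glued along it at an angle less than $\pi$.
\item A graph $y=u(t,x)$ in Fermi coordinates, smooth and minimal off $\Gamma$, where $u$ is $C^{1,1/2}$ on $\{x\ge0\}$ and on $\{x\le0\}$, and
\begin{equation}\label{sig}
u(t,0)\ge0,\qquad u_x(t,0^+)\le u_x(t,0^-).
\end{equation}
\end{enumerate}
\end{enumerate}
The area of $\varphi$ is the area of the immersion in (1).
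\end{defn}

We quote two results.

\begin{lem}\label{exist}
Let $X$ be a compact Riemannian $3$-manifold with strictly mean convex boundary, and let $\gamma\subset\partial X$ be a smooth closed $1$-manifold. Each of the following classes of properly embedded surfaces with boundary $\gamma$, if nonempty, has a smooth member of least area.
\begin{itemize}
\item[(A)] Disks. In this case the minimizer also has least area among all piecewise smooth maps of a disk spanning $\gamma$ \cite{MY}.
\item[(B)] Connected orientable surfaces of genus at most $n$, when $X$ is orientable and $\gamma$ is connected (\cite{Jo}, \cite{Wh}; see also \cite{DHW}).
\item[(C)] The isotopy class rel $\gamma$ of a connected orientable incompressible surface, when $X$ is orientable and irreducible \cite[Theorem 6.12]{HS}.
\end{itemize}
\end{lem}

By the Hopf lemma, these minimizers are transverse to $\partial X$.

\begin{lem}[\cite{Sc}]\label{schoen}
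A two-sided stable minimal surface in $M$ satisfies $|A|\le C/d$, where $d$ is the smaller of $1$ and the distance to its boundary or to $\partial M$.
\end{lem}

We also need the Hopf lemma with unbounded lower order terms.

\begin{lem}\label{hopf}
Let $Q=\{|t|<\tau,\ 0<s<\sigma\}$ and $0<\alpha<1$. Let $w\in C^2(Q)\cap C^1(\overline Q)$ be a nonnegative solution of $a^{jk}w_{jk}+b^jw_j+cw=0$. Assume that $(a^{jk})$ is bounded and uniformly elliptic, and that $|b|+|c|\le Cs^{\alpha-1}$. If $w(0)=0$ and $Dw(0)=0$, then $w\equiv0$.
\end{lem}

\begin{proof}
Let $L$ be the operator with $c$ replaced by $\min(c,0)$, so that $Lw\le0$. If $w\not\equiv0$, then $w>0$ in $Q$. Put $v=s+s^{1+\alpha/2}-t^2$. For small $\delta$ we have $Lv>0$ on $\{|t|<2\sqrt\delta,\ 0<s<\delta\}$, and $v\le0$ on the three sides other than $s=\delta$. Hence $w\ge\mu v$ on this rectangle for some $\mu>0$, which gives $w_s(0)\ge\mu$.
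\end{proof}

\section{Main Result}

Fix an admissible class $\F$, and let $m=\inf_{F\in\F}|F|$. In case (B), we decrease $n$ as far as possible without changing $m$. Then the infimum $m'\in(0,\infty]$ over spanning surfaces of genus less than $n$ satisfies $m'>m$.

\subsection{The Sequence}\

Let $\wM$ be the manifold obtained by replacing $\Gamma$ with boundary tori $T=\{r=0\}$, on which $(t,\theta)$ are local coordinates. Spanning surfaces correspond to properly embedded surfaces in $\wM$ which are transverse to $T$ and whose boundary is a section of $T\to\Gamma$.

All members of $\F$ give homotopic sections. This is clear in case (C). In the other cases, the boundary of one member is null-homologous in $\wM$, so its intersection number with any other member is zero. Fix one member, and let $\gamma\subset T$ be its boundary. Let $\wF\subset\F$ be the class in Lemma \ref{exist}, for $(\wM,\gamma)$, which contains it. Twisting in a collar of $T$ shows that each member of $\F$ agrees with a member of $\wF$ outside an arbitrarily thin tube.

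For $\eta<r_0/2$, consider the radial map which sends $r\in[0,\eta]$ to $0$ and maps $[\eta,r_0]$ linearly onto $[0,r_0]$. It is $(1+C\eta)$-Lipschitz for $g$, and it can be approximated by radial diffeomorphisms. So every surface $F$ is isotopic rel boundary to surfaces of area at most $(1+C\eta)|F\cap\{r\ge\eta\}|+o(1)$. It follows that the infimum of area over $\wF$ is $m$, and that
\begin{equation}\label{squeeze}
m\le(1+C\eta)\,|F\cap\{r\ge\eta\}|\qquad\text{for all }F\in\wF .
\end{equation}
In case (B), the same inequality holds with $m'$ for surfaces of smaller genus.

Choose a smooth positive convex function $f$ on $[0,\infty)$ with $f'(0)<0$ and $f(s)=s$ for $s\ge1$. Choose a cutoff $\beta$ equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Define a metric on $\wM$ by
$$g_\e=dt^2+dr^2+\e^2f(r/\e)^2d\theta^2+\beta(r/\e)\,q$$
in the tube, and by $g_\e=g$ elsewhere. It has the following properties.
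\begin{itemize}
\item It equals $g$ on $\{r\ge3\e\}$, and $g_\e\to g$ uniformly as tensors on $\wM$. Also $g\le Cg_\e$.
\item The boundary $T$ is strictly mean convex, and $\gamma$ has bounded length and curvature.
\item On $\{r\le2\e\}$ it is locally the product of a line and a nonpositively curved surface. Its sectional curvature is $O(1/\e)$ on $\{2\e\le r\le3\e\}$.
\item On $\{r\ge\e\}$ its Christoffel symbols in $(t,x,y)$ are bounded independently of $\e$. So \eqref{lap} holds there, and the Hessian of $t$ is bounded in the whole tube.
\end{itemize}

Let $\e_i\to0$, and let $F_i\in\wF$ have least area for $g_{\e_i}$, as given by Lemma \ref{exist}. Quantities on $F_i$ are measured in $g_{\e_i}$. We claim that, for $s\le r_0$,
\begin{gather}
|F_i|\to m,\qquad |F_i\cap\{r\le3\e_i\}|\to0,\label{P1}\\
|F_i\cap\{2\e_i\le r\le s\}|\le Cs,\qquad \int_{F_i\cap\{2\e_i\le r\le r_0\}}\frac{\nu_r^2}{r}\le C,\label{P2}\\
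\int_{F_i}|A|^2\le C.\label{P3}
\end{gather}

Since $g_\e\to g$, we have $\limsup|F_i|\le m$. Together with \eqref{squeeze} for $\eta=3\e_i$, this gives \eqref{P1}.

For \eqref{P2}, let $\xi(r)$ be $\min((r-\e_i)_+,s)$ times a fixed cutoff which equals $1$ on $[0,r_0]$ and vanishes near $2r_0$. Integrating $\operatorname{div}(\xi\nabla r)$ over $F_i$ and using \eqref{lap}, we get
$$\int_{F_i\cap\{\e_i<r\le s\}}(1-\nu_r^2)+\int_{F_i}\frac{\xi}{r}(1-\nu_\theta^2)\le Cs.$$
Now $\nu_r^2\le1-\nu_\theta^2$, and $\xi/r\ge1/2$ for $2\e_i\le r\le s$. This gives the first bound. The choice $s=\e_i$ gives the second.

By \eqref{P2}, the part of $F_i$ where the ambient curvature may be as large as $C/\e_i$ has area $O(\e_i)$. Elsewhere the ambient curvature is bounded above. Since $\chi(F_i)$ is bounded, the Gauss equation and the Gauss--Bonnet formula
$$\frac12\int_{F_i}|A|^2=\int_{F_i}\sec(TF_i)+\int_\gamma k_g-2\pi\chi(F_i)$$
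give \eqref{P3}.

\subsection{The Limit}\

The maximum principle keeps $F_i$ a definite distance from $\partial M$. By Lemma \ref{schoen} and the area bound, a subsequence converges smoothly on compact subsets of $M-\Gamma$, with finite multiplicity, to a properly embedded minimal surface $\Sigma$.

We record the multiplicity as follows. After a diagonal argument, there are a finite covering $\varphi:\So\to\Sigma$ and embeddings of an exhaustion of $\So$ into the $F_i$ which converge smoothly to $\varphi$. For each compact $K\subset M-\Gamma$, their images eventually contain $F_i\cap K$. We use these embeddings to identify compact parts of $\So$ with parts of $F_i$. The immersion $\varphi$ is two-sided. By \eqref{P1}--\eqref{P3},
\begin{equation}\label{lim}
|\So|=m,\quad |\So\cap\{r\le s\}|\le Cs,\quad
\int_{\So}|A|^2+\int_{\So\cap\{r<r_0\}}\frac{\nu_r^2}{r}<\infty,\quad |A|\le\frac Cr,
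\end{equation}
and $F_i\to\varphi$ as varifolds in $(M,g)$.

\begin{thm}\label{main}
Let $\F$ be an admissible class. There is a wrapped minimal surface $\varphi:S\to M$ of area $\inf_{F\in\F}|F|$, and there are embeddings $\varphi_i:S\to M$ with images in $\F$ which converge to $\varphi$ uniformly and as varifolds. The surface $\varphi(S)-\Gamma$ has finite total curvature and satisfies $|A|\le Cr^{-1/2}$.

In case (A), $\varphi$ is injective on $S-\varphi^{-1}(\Gamma)$, and each component of $\lambda$ is a point or an arc.
\end{thm}

The proof takes nine steps. In the tube, let $e_3$ be the unit normal of the level sets of $t$, and put $\psi=\langle\nu,e_3\rangle$. For Fermi coordinates centered at $p\in\Gamma$, let $R=(t^2+r^2)^{1/2}$ and $B_\rho=\So\cap\{R<\rho\}$.

\step{1} We have $|B_\rho|\le C\rho^2$ uniformly in $p$, and $r|A|+|\psi|\to0$ uniformly on $\So$ as $r\to0$.

\begin{proof}
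Let $Y=\zeta(R)(t\partial_t+r\partial_r)$, where $\zeta$ is a cutoff. The intrinsic gradient of $r$ satisfies
$$\langle\nabla r,Y\rangle=\langle\partial_r,Y\rangle-\nu_r\langle\nu,Y\rangle=O(r+|\nu_r|).$$
Cut $Y$ off between $r=s$ and $r=2s$. By \eqref{lim}, the resulting error in the first variation formula is at most
$$\frac Cs\int_{\{r<2s\}}(r+|\nu_r|)\le Cs+C\Big(\int_{\{r<2s\}}\frac{\nu_r^2}{r}\Big)^{1/2}\longrightarrow0 .$$
Hence $\int_{\So}\operatorname{div}Y=0$. The usual monotonicity argument now shows that $e^{C\rho}\rho^{-2}|B_\rho|$ is nondecreasing. This proves the area bound.

Take points $z_k\in\So$ with $r(z_k)\to0$, and rescale by $1/r(z_k)$ about the nearest points of $\Gamma$. By the area and curvature bounds, a subsequence converges smoothly, with finite multiplicity, in the complement of a line $\ell\subset\BR^3$. The limit is flat because $\int|A|^2<\infty$. Thus $r|A|\to0$.

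If $\psi(z_k)$ stays away from $0$, the limit contains a punctured plane transverse to $\ell$. Then $\So$, and hence $F_i$ for large $i$, contains a loop homotopic in $\wM$ to a nonzero multiple of a meridian. But a meridian has intersection number $\pm1$ with $F_i$, while a loop in the two-sided surface $F_i$ has intersection number $0$ with it.
\end{proof}

\step{2} There is $\alpha\in(0,1/2)$ such that $\int_{B_\rho}|A|^2\le C\rho^{2\alpha}$ uniformly in $p$, and $|A|\le Cr^{\alpha-1}$.

\begin{proof}
Complete $e_3$ to a smooth orthonormal frame near $p$, and write $\nu$ in this frame as
$$N=\big(\sqrt{1-\psi^2}\cos\vartheta,\ \sqrt{1-\psi^2}\sin\vartheta,\ \psi\big).$$
By Step 1 we may assume $|\psi|\le1/2$, so $d\vartheta$ is a smooth closed form. The differential of $N$ is minus the shape operator, up to a bounded error. The shape operator is trace free. So, with the appropriate orientation and for unit vectors $v$,
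\begin{equation}\label{gauss}
|dN(v)|\le\frac{|A|}{\sqrt2}+C,\qquad
d\psi\wedge d\vartheta=\Big(\frac{|A|^2}{2}+O(1+|A|)\Big)\,d\text{area}.
\end{equation}

Let $E(\rho)=\int_{B_\rho}|A|^2$. By the coarea formula and Step 1, there is a regular value $s\in(\rho,2\rho)$ of $R$ with
$$L:=\int_{\partial B_s}(1+|A|)\le C\big(E(2\rho)-E(\rho)+\rho^2\big)^{1/2}.$$
The function $\psi_\delta=\operatorname{sign}(\psi)(|\psi|-\delta)_+$ vanishes near $\Gamma$. Therefore
$$\int_{B_s}d\psi_\delta\wedge d\vartheta=\int_{\partial B_s}\psi_\delta\,d\vartheta.$$
For each component $c$ of $\partial B_s$, we claim that
$$\Big|\int_c\psi_\delta\,d\vartheta\Big|\le\Big(\int_c|d\psi|+|d\vartheta|\Big)^2.$$
If $c$ is an arc, its ends tend to $\Gamma$, so $\sup_c|\psi|\le\int_c|d\psi|$. If $c$ is closed and $\int_cd\vartheta=0$, we may subtract a constant from $\psi_\delta$. In the remaining case $\int_c|d\vartheta|\ge2\pi>\sup|\psi|$. This proves the claim.

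Summing over $c$ and letting $\delta\to0$, we get $E(\rho)\le CL^2+C\rho^2$ from \eqref{gauss}. Hence $E(\rho)\le\frac{C}{C+1}E(2\rho)+\rho^2$, and iteration gives the integral bound. Since $|A|\le C/r$, the surface is a graph with bounded derivatives on balls of radius comparable to $r$. Interior estimates then give $|A|\le C(r^{-1}E(2r)^{1/2}+1)$, where $E$ is centered at the nearest point of $\Gamma$.
\end{proof}

A {\em slice} is a level set of $t$ in $\So\cap\{r<r_1\}$, where $r_1$ is small and fixed. By Steps 1 and 2, a slice is a smooth curve, with curvature at most $Cr^{\alpha-1}$ in the $(x,y)$-plane. So we may assume that $(r^2)''\ge1$ along it, with respect to Euclidean arclength. Each component is then either a {\em ray}, running from $r=0$ to $r=r_1$, or a {\em chord}, with both ends on $r=r_1$. By properness, only finitely many components of a slice meet $\{r\le r_1/2\}$.

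On each component, $r$ is at least $1/\sqrt2$ times the arclength from the innermost point. Hence its total curvature in $\{r\le\sigma\}$ is $O(\sigma^\alpha)$. In particular, a ray has a limiting direction at $\Gamma$.

\step{3} Fix $p\in\Gamma$, at level $t=0$. Let the unit complex numbers $\omega_1,\dots,\omega_J$ be the directions of the rays at this level, repetitions included. For every small $\sigma$, there are $\tau\in(0,\sigma^2)$ and disjoint {\em half-sheets} $H_1,\dots,H_J\subset\So$ which $\varphi$ maps diffeomorphically onto graphs
$$x+iy=\omega_j\big(s+iu_j(t,s)\big),\qquad |t|\le\tau,\quad 0<s\le2\sigma,$$
with the following properties.
\begin{itemize}
\item[(a)] The function $u_j$ is $C^{1,\alpha}$ up to $s=0$, with $u_j(0)=0$, $Du_j(0)=0$ and $|Du_j|\le C\sigma^\alpha$.
\item[(b)] The closures of the $H_j$ cover $\So\cap\{|t|\le\tau,\ r\le\sigma\}$. The slice of $H_j$ at level $t$ belongs to a ray if $u_j(t,0)=0$. Otherwise it belongs to a chord, which continues into a half-sheet $H_k$ with $\omega_k=-\omega_j$.
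\item[(c)] If $\omega_j=\omega_k$, then $u_j=u_k$.
\end{itemize}

\begin{proof}
Take $\sigma$ so small that no chord at level $0$ meets $\{r\le4\sigma\}$. For small $\tau$, the set $\So\cap\{|t|\le\tau,\ \sigma/2\le r\le3\sigma\}$ consists of $J$ thin strips around the rays at level $0$. Follow a slice of the $j$-th strip inward. Its direction stays within $C\sigma^\alpha$ of $-\omega_j$, so it is a graph over $s$. It can be continued as long as $s>0$, because $r\ge s$. This defines $u_j$.

Since $|\psi|$ is small, $Du_j$ is bounded. Step 2 then gives $|D^2u_j|\le Cs^{\alpha-1}$, so $u_j$ is $C^{1,\alpha}$ up to the edge. The derivative $\partial_su_j(0)$ vanishes by the choice of $\omega_j$, and $\partial_tu_j(0)$ vanishes because $\psi\to0$. This proves (a).

A slice component which meets $\{r\le\sigma\}$ passes through one strip if it is a ray, and through two if it is a chord. In the second case $|\omega_j+\omega_k|\le C\sigma^\alpha$. The finitely many directions do not depend on $\sigma$, so $\omega_k=-\omega_j$ once $\sigma$ is small. This proves (b), and also that the $H_j$ are disjoint.

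If $\omega_j=\omega_k$, the two graphs are ordered, since $\Sigma$ is embedded. Both solve the minimal surface equation
\begin{equation}\label{mse}
a^{kl}(z,u,Du)\,u_{kl}=b(z,u,Du),\qquad z=(t,s).
\end{equation}
By the bound on the second derivatives, their difference satisfies the hypotheses of Lemma \ref{hopf}. This proves (c).
\end{proof}

A {\em box} at $p$ is a set $\{t_1\le t\le t_2,\ r\le\sigma\}$, where $\sigma,\tau$ are as above and $-\tau\le t_1<t_2\le\tau$. Its {\em wall} is the face $r=\sigma$. For large $i$, the surface $F_i$ meets the wall in $J$ disjoint arcs transverse to the levels, one for each half-sheet. Next we examine how $F_i$ joins them.

\step{4} After passing to a subsequence, there is a countable dense set of {\em good} levels $t$ with the following properties. They are regular levels for every $F_i$. For small $\eta$ and then large $i$, the slice of $F_i$ in the annulus $\{r\le\eta\}$ at a good level contains no closed curve. One of its arcs joins $T$ to a ray, called the {\em free ray}, and the other arcs join the remaining rays in pairs. This pairing is independent of $i$. Each arc of the second kind cuts a disk off the annulus, and this disk meets $r=\eta$ in an angle of at least $\pi-o(1)$, as $i\to\infty$ and then $\eta\to0$.

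\begin{proof}
Let $k$ be the geodesic curvature of a slice of $F_i$ inside its level annulus. The ambient Hessian of $t$ is bounded, so $|k|\,|\nabla^{F_i}t|\le C(1+|A|)$. Put
$$\delta_i=\e_i+|F_i\cap\{r\le3\e_i\}|,\qquad w_i=(r+\delta_i)^{-1/4}.$$
By \eqref{P1} and \eqref{P2}, we have $\delta_i\to0$ and $\int_{F_i}w_i^2\le C$. Let $\Phi_i(t)$ be the integral of $w_i|k|$ over the slice of $F_i$ in $\{r<r_1\}$. The coarea formula and \eqref{P3} give $\int\Phi_i\,dt\le C$.

By the theorems of Sard and Fatou, any interval contains a level which is regular for every $F_i$ and at which $\Phi_i$ is bounded along a subsequence. Apply this successively to a countable base of intervals, and diagonalize. At each of the resulting levels, the slice of $F_i$ in $\{r\le\eta\}$ has total curvature at most $C_t(\eta+\delta_i)^{1/4}$. Moreover, the positive part of the Gauss curvature of this annulus has integral $O(\eta^2+\e_i)$.

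Take $\eta$ so small that no chord at this level meets $\{r\le\eta\}$. The slice of $F_i$ has exactly one endpoint on $T$, so one arc crosses the annulus. A closed curve in the slice would therefore bound a disk, which contradicts the Gauss--Bonnet formula. Each remaining arc cuts off a disk with two corners of angle $\pi/2+o(1)$. If this disk meets $r=\eta$ in an angle $\Theta$, then Gauss--Bonnet gives $2\pi\le\Theta+\pi+o(1)$. Finally, there are finitely many possible pairings at each level, so another diagonal argument makes them independent of $i$ for large $i$.
\end{proof}

Consider a good level of a box at $p$. Outside $\{r\le\eta\}$ the convergence is smooth. So for large $i$, the slice of $F_i$ in $\{r\le\sigma\}$ has no closed curve. It singles out one {\em free half-sheet}, and it pairs the others, either along chords or as in Step 4.

\step{5} For small $\sigma$, the direction $\omega_j$ of the free half-sheet is the same at all good levels of the box. Moreover, two good levels with the same free half-sheet have the same pairing.

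\begin{proof}
Restrict to a subsequence along which the cyclic order of the $J$ wall arcs of $F_i$ is constant. This does not change the pairings. Regard these arcs as $J$ points on a circle. To each gap between consecutive points, assign the corresponding angle in $[0,2\pi]$ between their directions $\omega_j$. It differs from the actual angle on the wall by $O(\sigma^\alpha)$, and the assigned angles add up to $2\pi$.

Each pair cuts off an interval of the circle which does not contain the free point. Any two of these intervals are nested or disjoint. We claim that each has total assigned angle at least $\pi$. For a chord the total is exactly $\pi$, by Step 3(b). For a pair of rays it is at least $\pi-C\sigma^\alpha$, by Step 4. The possible totals form a finite set independent of $\sigma$, so the claim holds for small $\sigma$.

Call a gap {\em large} if its angle is at least $\pi$. An innermost interval consists of a single gap, which must be large. We may assume $J>1$. If there is just one large gap, all the intervals are nested around it, and both the pairing and the free point are determined.

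Otherwise two gaps have angle $\pi$ and the rest have angle $0$. The points then form two clusters with opposite directions. An interval which contains exactly one large gap has one end in each cluster. An interval which contains both has its ends in one cluster and contains the whole of the other. Its ends therefore lie in the cluster of the free point, one on each side of that point. It follows that the free point lies in the strictly larger cluster, and this determines its direction.

Suppose that $a$ intervals contain only the first large gap and $b$ contain only the second. They are nested around these gaps, and $a+b$ is the size of the smaller cluster. The remaining points of the larger cluster are consecutive, and they are paired symmetrically about the free point. So the free point determines $a$ and $b$, and hence the pairing.
\end{proof}

By Steps 5 and 3(c), the free half-sheets at all good levels of the box are graphs of the same function $u$. We have $u(t,0)=0$ at the good levels, hence at all levels. By Schauder theory \cite[Chapter 6]{GT}, $u$ is smooth up to $s=0$. The graphs obtained from overlapping boxes agree at good levels, so they agree near $\Gamma$. They form a {\em collar} $\Sigma_0\subset\Sigma$, which is smooth up to $\Gamma$ and meets each level in one ray.

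Several half-sheets of $\So$ may lie over $\Sigma_0$, so the free one could still jump with $t$. Such a jump would be a boundary branch point. We exclude it by a topological argument.

\step{6} There is $\eta_0>0$ such that the following hold for large $i$.
\begin{itemize}
\item[(a)] If $W$ is a box with $\sigma\le\eta_0$ and good end levels, then each component of $F_i\cap W$ is a disk.
\item[(b)] If $W=\{r\le\eta\}$, where $\eta\le\eta_0$ is a regular value of $r$ on $\So$, then each component of $F_i\cap W$ which meets $\gamma$ is an annulus.
\end{itemize}
Consequently, the free half-sheet and the pairing are the same at all good levels of a small box.

\begin{proof}
Regard $W$ as a subset of $\wM$, and write $\eta$ for its radius in both cases. We first show that each component of $F_i\cap W$ is $\pi_1$-injective in $W$. If not, the loop theorem gives an embedded disk $D$ in the interior of $W$ such that $D\cap F_i=\partial D$ is essential in $F_i\cap W$.

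The curve $\partial D$ bounds a disk $D'\subset F_i$. This is clear in cases (A) and (C). If it failed in case (B), we could compress along $D$ and discard any closed component, obtaining a surface of smaller genus. Then $m'\le(1+C\eta)|F_i|$, which is false for small $\eta_0$ and large $i$.

After smoothing, $(F_i-D')\cup D$ belongs to $\wF$. In case (C) this uses irreducibility. By \eqref{squeeze} and \eqref{P1},
$$|D'\cap\{r\ge\eta\}|\le C\eta+o(1).$$
For small $\eta_0$, the monotonicity formula shows that $D'$ cannot reach $r=r_0$. By \eqref{lap}, it follows that $D'\subset\{r<\eta\}$. Since $\partial D$ is essential in $F_i\cap W$, the disk $D'$ is not contained in $W$. So it contains a whole component of $F_i\cap\partial W$, lying in $\{0<r<\eta\}$. This is impossible for a tube. For a box, such a component would be a closed curve in a good slice, which is also impossible. This proves injectivity.

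In (a), $W$ is a solid torus. One curve of $F_i\cap\partial W$ crosses the annulus $T\cap W$, and it does so once. The other curves lie in the complementary annulus of $\partial W$ and miss an arc crossing it, so they are null-homotopic. By injectivity, a component bounded in part by such a curve is a disk. Any other component is orientable, has one boundary curve and has cyclic fundamental group. So it is a disk too.

In (b), the component $G_i$ in question is orientable, has abelian fundamental group, and has a boundary curve which is essential in $W$. So it is an annulus. Its second boundary curve $c_i$ lies on $r=\eta$, and $t$ has degree $\pm1$ on it.

Now take two good levels of a box, and take $\eta<\sigma$ small. For large $i$, the free rays at both levels meet $r=\eta$ in the component $\hat c$ of $\So\cap\{r=\eta\}$ which corresponds to $c_i$. This component covers a component of $\Sigma_0\cap\{r=\eta\}$, and the degree is one. So $\hat c$ meets every level exactly once, and over the box it lies in a single half-sheet. Hence the two free half-sheets agree, and Step 5 shows that the pairings agree.
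\end{proof}

\step{7} The map $\varphi$ extends to a compact surface $S$, and is a uniform limit of embeddings onto surfaces $F_i$. It satisfies Definition 2.2 with $\alpha$ in place of $1/2$.

\begin{proof}
Add to $\So$ an endpoint for each ray, at every level. Identify the endpoints of two rays at the same level when they lie in paired half-sheets. Good levels are dense, so this rule is consistent on overlapping boxes. Chords persist under small changes of $t$, so every chord also joins paired half-sheets. Call the resulting space $S$, and extend $\varphi$ by continuity.

Over a box, $S$ is a disjoint union of closed disks, one for the free half-sheet and one for each pair. So $S$ is a compact surface, and its boundary consists of the edges of the free half-sheets. These half-sheets are smooth up to their edges and are disjoint from $\lambda$. This gives conditions (1) and (2) of Definition 2.2.

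Consider a pair $H_j,H_k$. If $\omega_k\ne-\omega_j$, then $u_j(t,0)=u_k(t,0)=0$ for all $t$, by Step 3(b). Both half-sheets are then smooth up to the edge, and we are in case (3a).

If $\omega_k=-\omega_j$, rotate the coordinates so that these directions are $\pm1$ and the interval cut off by the pair is the upper half circle. The pair forms a graph $y=u(t,x)$ which is $C^{1,\alpha}$ on each side of $x=0$. At a good level with a chord, the region above the chord misses the axis, so $u(t,0)>0$. At a good level with two rays, the upper angle is at least $\pi$ by Step 4, so $u_x(t,0^+)\le u_x(t,0^-)$. By continuity, \eqref{sig} holds for all $t$.

Given $\delta>0$, cover $\Gamma$ by finitely many boxes of diameter less than $\delta$, as in Step 6, placed end to end along good levels. The surface $\Sigma$ is transverse to their faces and edges. So for large $i$, smooth convergence gives a homeomorphism $\varphi_i$ from the part of $S$ outside the boxes onto the part of $F_i$ outside them. It is $\delta$-close to $\varphi$ and respects the faces and edges.

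Extend $\varphi_i$ over the remaining arcs at the end levels, which have the same pairing in $S$ and in $F_i$. Then extend it over $\partial S$. Inside each box, both surfaces are unions of disks, by Step 6(a), and $\varphi_i$ now matches their boundaries. So it extends to a homeomorphism $S\to F_i$ which preserves each box, and is therefore $\delta$-close to $\varphi$. Let $\delta\to0$.
\end{proof}

\step{8} The graphs in Step 7 are $C^{1,1/2}$ on each side, and $|A|\le Cr^{-1/2}$.

\begin{proof}
Let $Z=\{x=0,\ u=0\}$, and let $Z'$ be the boundary of $Z$ in the line $x=0$. We work in a smaller rectangle. If $Z'$ is empty, $u$ is smooth on each side.

Let $z_0\in Z'$. The two one-sided gradients of $u$ agree at $z_0$, since $z_0$ is a limit of points of the line at which $u$ is smooth. So the induced metric is $h_0+O(|z-z_0|^\alpha)$ for a constant metric $h_0$. Let $D_\rho$ be the $h_0$-disk of radius $\rho$ about $z_0$, and put
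$$e(\rho)=\frac12\int_{D_\rho-Z}|A|^2.$$
By Step 2, $e(\rho)\le C\rho^{2\alpha}$. The function $\psi$ extends continuously by $0$ on $Z$, and $|\psi|\le C\rho^\alpha$ on $D_\rho$. The function $\vartheta$ is single valued off $Z$, because $Du$ is small. Apply Stokes' theorem to $\psi_\delta\,d\vartheta$, let $\delta\to0$, and use \eqref{gauss}. For almost every $\rho$ we obtain
$$e(\rho)\le\Big|\int_{\partial D_\rho}\psi\,\vartheta'\Big|+C\rho^{1+\alpha},$$
where the derivative and the integral refer to $h_0$-arclength.

If $\partial D_\rho$ meets $Z$, then $\psi$ has a zero on this circle of length $2\pi\rho$. Wirtinger's inequality gives $\|\psi\|_{L^2}\le2\rho\|\psi'\|_{L^2}$. If $\partial D_\rho$ misses $Z$, then $\int\vartheta'=0$, so we may subtract the mean of $\psi$, after which the same inequality holds. In both cases,
$$\Big|\int_{\partial D_\rho}\psi\,\vartheta'\Big|\le\rho\int_{\partial D_\rho}(\psi'^2+\vartheta'^2).$$
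By \eqref{gauss}, $\psi'^2+\vartheta'^2\le(1+C\rho^\alpha)|A|^2/2+C\rho^{-\alpha}$. Since $\alpha<1/2$, we conclude that
$$e(\rho)\le(1+C\rho^\alpha)\,\rho\,e'(\rho)+C\rho^{1+\alpha}.$$
Thus $(e/\rho)'\ge-C\rho^{\alpha-1}(1+e/\rho)$. Integrating from $\rho$ to a fixed radius gives $e(\rho)\le C\rho$, uniformly in $z_0$.

Now let $z\notin Z$ and $d=\operatorname{dist}(z,Z')$. Let $U$ be the disk of radius $d$ about $z$. By the last estimate, $\int_{U-Z}|D^2u|^2\le Cd$. The segment $U\cap\{x=0\}$ is either disjoint from $Z$ or contained in $Z$. We view \eqref{mse} as a linear equation with $C^\alpha$ coefficients and right side.

If the disk of radius $d/8$ about $z$ misses $Z$, subtract from $u$ its best affine approximation there, and use the interior Schauder estimate. Otherwise $z$ lies near the center of a half-disk of radius $d/2$ in $U$, on whose diameter $u=0$. In that case, subtract $x$ times the mean of $u_x$ on the half-disk, and use the boundary Schauder estimate. In both cases, the Poincar\'e inequality gives
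$$|D^2u(z)|\le C\big(d^{-1}\|D^2u\|_{L^2(U-Z)}+1\big)\le Cd^{-1/2}.$$
Since $d\ge|x|$, the function $u$ is $C^{1,1/2}$ on each side. Since $r\le|x|+|u|\le Cd$, we also get $|A|\le Cr^{-1/2}$. On the other local pieces $|A|$ is bounded, and $S$ is compact.
\end{proof}

\step{9} In case (A), $\lambda$ contains no circle, and $\varphi$ is injective on $\So$.

\begin{proof}
Let $\eta$ be a small regular value, and let $G_i,c_i$ be as in Step 6. Suppose that $F_i\cap\{r=\eta\}$ has a component $c'\ne c_i$ which is essential in the torus $r=\eta$. Then $c_i$ and $c'$ cobound an annulus in this torus, of area $O(\eta)$. They also cobound an annulus in the disk $F_i$. The latter annulus enters $\{r>\eta\}$ along $c_i$, so it reaches $r=r_0$ by \eqref{lap}. By monotonicity, its area is bounded below independently of $\eta$ and $i$. Replacing it by the first annulus gives a map of a disk with smaller area, contrary to Lemma \ref{exist}(A).

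So $\hat c$ is the only component of $\So\cap\{r=\eta\}$ on which $t$ has nonzero degree. In particular, $\varphi$ has multiplicity one over $\Sigma_0$. Also, $\lambda$ contains no circle, because the half-sheets along such a circle would meet $r=\eta$ in further closed curves transverse to the levels.

Near each of its points, $\lambda$ lies in the middle line of a rectangle made of two half-sheets. Hence its components are points and arcs. Consider the points of $\lambda$ at which the two half-sheets belong to different components of $\So$. Near such a point the whole middle line lies in $\lambda$, so these points form a closed $1$-manifold. As $\lambda$ contains no circle, there are no such points. Since $S$ is connected, it follows that $\So$ is connected. The covering $\So\to\Sigma$ therefore has constant degree, and this degree is one.
\end{proof}

This completes the proof of Theorem \ref{main}. \qed

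\begin{cor}
Theorem \ref{main} also holds in $\BR^3$ and in $\BH^3$.
\end{cor}

\begin{proof}
Take $M$ to be a closed ball with $\Gamma$ in its interior. There is a radial $1$-Lipschitz diffeomorphism of the whole space onto the interior of $M$ which fixes a smaller ball containing $\Gamma$. So restricting the class to $M$ does not change the infimum.
\end{proof}

For disks, the conclusion does not depend on our choice of minimizing sequence.

\begin{cor}
In case (A), every varifold limit $V$ of a minimizing sequence is the multiplicity one varifold of a wrapped minimal disk, with all the properties in Theorem \ref{main}.
\end{cor}

\begin{proof}
By the interior regularity theorem for minimizing sequences of embedded disks \cite{AS}, \cite{MSY}, $V$ is a smooth embedded surface with positive integer multiplicities away from $\Gamma\cup\partial M$. Choose a $C^1$-small smooth function $\zeta\ge0$ which vanishes exactly on $\Gamma\cup\operatorname{spt}V$, and to infinite order there. Put $g'=(1+\zeta)g$. The given sequence shows that the infimum for $g'$ is still $m$.

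Let $\varphi$ be given by Theorem \ref{main} for $g'$. It is a varifold limit of embedded disks spanning $\Gamma$, so its $g$-area is at least $m$. Hence $\zeta=0$ on its image. Thus $g$ and $g'$ agree to infinite order along the image, and $\varphi$ is a wrapped minimal disk for $g$ as well. Its image lies in $\Gamma\cup\operatorname{spt}V$ and it has multiplicity one, so its varifold is at most $V$. Both varifolds have mass $m$, so they are equal.
\end{proof}

\section{Concluding Remarks}

The coincidence set cannot be avoided. If $\lambda$ is empty in case (A), then $\varphi$ is a smooth embedded minimal disk, which in $\BR^3$ lies in the convex hull of $\Gamma$. Almgren and Thurston \cite{AT} constructed unknots which bound no embedded disk in their convex hulls. For these curves $\lambda\ne\emptyset$.

The exponent $1/2$ is classical for the linear thin obstacle problem \cite{Ri}. It cannot be improved for the graphs in Definition 2.2(3b) either. Let the obstacle be the $t$-axis in $\BR^3$, and consider the Weierstrass representation
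$$t+ix=w^2-\tfrac12\overline w^{\,4},\qquad y=\tfrac43\operatorname{Re}w^3,\qquad \operatorname{Re}w\ge0 .$$
Near the origin, this is a graph which satisfies \eqref{sig}, touches the axis exactly for $t\le0$, and is minimal elsewhere. It has $u(t,0)\sim\frac43t^{3/2}$ as $t\to0^+$. This example is local, and we do not prove that it occurs inside a global minimizer.

Incompressibility cannot be dropped in case (C). Attach a small handle to a flat disk in $\BR^3$. The infimum of area in the resulting isotopy class is the area of the disk, and the handle is lost in the limit. Case (B) allows such a loss, and so it needs no hypothesis of this kind.

Finally, we have assumed throughout that $\Gamma$ is smooth, as smoothness up to the boundary requires. We make no claim about rough curves, or about the number of components of $\lambda$. In view of Lewy's work \cite{Le} on the linear problem, it is natural to ask whether this number is finite when $M$ and $\Gamma$ are real analytic.

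\begin{thebibliography}{DHW}

\bibitem[AS]{AS} F.J. Almgren and L. Simon, {\em Existence of embedded solutions of Plateau's problem}, Ann. Scuola Norm. Sup. Pisa (4) {\bf 6} (1979) 447--495.

\bibitem[AT]{AT} F.J. Almgren and W.P. Thurston, {\em Examples of unknotted curves which bound only surfaces of high genus within their convex hulls}, Ann. of Math. {\bf 105} (1977) 527--538.

\bibitem[AC]{AC} I. Athanasopoulos and L.A. Caffarelli, {\em Optimal regularity of lower dimensional obstacle problems}, Zap. Nauchn. Sem. POMI {\bf 310} (2004) 49--66.

\bibitem[CG]{CG} D. Calegari and D. Gabai, {\em Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. {\bf 19} (2006) 385--446.

\bibitem[Co]{Co} B. Coskunuzer, {\em Embedded Plateau problem}, arXiv:1005.1723.

\bibitem[DHW]{DHW} A. De Rosa, A. Halavati and L. Wang, {\em Min-max construction of anisotropic minimal surfaces with genus bound}, arXiv:2606.30098.

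\bibitem[FRS]{FRS} X. Fern\'andez-Real and J. Serra, {\em Regularity of minimal surfaces with lower dimensional obstacles}, arXiv:1802.07607.

\bibitem[FS]{FS} M. Focardi and E. Spadaro, {\em How a minimal surface leaves a thin obstacle}, arXiv:1804.02890.

\bibitem[Ga]{Ga} R. Gao, {\em Boundary branch points of Douglas--Rad\'o disks in $\BR^3$}, arXiv:2611.41708.

\bibitem[GT]{GT} D. Gilbarg and N.S. Trudinger, {\em Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem[Gu]{Gu} Y. Guo, {\em Boundary regularity of area-minimizing disks in $\BR^3$. I. The straight-boundary case}, arXiv:2612.03054.

\bibitem[HaS]{HaS} R. Hardt and L. Simon, {\em Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. {\bf 110} (1979) 439--486.

\bibitem[HS]{HS} J. Hass and P. Scott, {\em The existence of least area surfaces in 3-manifolds}, Trans. Amer. Math. Soc. {\bf 310} (1988) 87--114.

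\bibitem[Jo]{Jo} J. Jost, {\em Existence results for embedded minimal surfaces of controlled topological type, I}, Ann. Scuola Norm. Sup. Pisa (4) {\bf 13} (1986) 15--50.

\bibitem[Le]{Le} H. Lewy, {\em On a variational problem with inequalities on the boundary}, J. Math. Mech. {\bf 17} (1968) 861--884.

\bibitem[MSY]{MSY} W. Meeks, L. Simon and S.T. Yau, {\em Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature}, Ann. of Math. {\bf 116} (1982) 621--659.

\bibitem[MY]{MY} W. Meeks and S.T. Yau, {\em The existence of embedded minimal surfaces and the problem of uniqueness}, Math. Z. {\bf 179} (1982) 151--168.

\bibitem[Ni]{Ni} L. Nirenberg, {\em On nonlinear elliptic partial differential equations and H\"older continuity}, Comm. Pure Appl. Math. {\bf 6} (1953) 103--156.

\bibitem[Ri]{Ri} D. Richardson, {\em Variational problems with thin obstacles}, Thesis, University of British Columbia, 1978.

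\bibitem[Sc]{Sc} R. Schoen, {\em Estimates for stable minimal surfaces in three dimensional manifolds}, Ann. of Math. Stud. {\bf 103} (1983) 111--126.

\bibitem[Wh]{Wh} B. White, {\em Existence of smooth embedded surfaces of prescribed genus that minimize parametric even elliptic functionals on 3-manifolds}, J. Differential Geom. {\bf 33} (1991) 413--443.

\end{thebibliography}

\end{document}
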